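\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,a4}

\newcommand{\R}{{\mathbb{R}}}
\newcommand{\C}{{\mathbb{C}}}
\newcommand{\B}{{\mathbb{B}}}
\def\pa{\partial}
\def\eps{\varepsilon}

\newtheorem{lemm}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{rem}{Remark}
\newtheorem{coro}{Corollary}
\newtheorem{theo}{Theorem}
\newenvironment{demo}{\noindent {\it Proof.--} }{\hfill$\square$\medskip}

\begin{document}

\title{Heat expansions and real analyticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Let $(M,g)$ be a smooth closed Riemannian manifold of dimension $n\ge 2$, with Laplacian $\Delta_g\le 0$. The spectrum determines the {\it heat coefficients} $a_k(g)$, defined by
\[ (4\pi t)^{n/2}\,{\rm Trace}(e^{t\Delta_g})\sim \sum_{k=0}^\infty a_k(g)t^k ,\qquad t\to0^+ . \]
Up to terms at least cubic in the curvature, $(-1)^ka_k$ is, for $k\geq 3$, a positive quadratic form in the derivatives of order $k-2$ of the Ricci tensor \cite{BGO}. This fact lies behind the compactness theorems for isospectral metrics in dimensions 2 and 3 \cite{OPS,LWZ}. These theorems use each $a_k$ separately, with no control of the constants as $k\to\infty$.

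Zelditch asked whether the spectrum detects {\it real analyticity} (see \cite{Zhou} for references). For Hill's equation this is a theorem of Trubowitz \cite{Tru}. J.~Zhou \cite{Zhou} has just proved it for the boundaries of strictly convex plane domains, from the growth of the Marvizi--Melrose invariants. For closed manifolds, van den Berg, Gilkey and Kirsten \cite{BGK} showed that the $a_k$'s grow at most factorially for analytic metrics, and can grow arbitrarily fast for smooth ones. We know of no converse, even for surfaces. We prove the converse here, in every dimension and with no geometric assumption.

The difficulty is that no factor $C^k$ may be lost. A wave of frequency $\lambda$ and amplitude $e^{-\rho\lambda}$ in the metric contributes about $(\lambda^2/4)^ke^{-2\rho\lambda}/k!$ to $|a_k|$. Products of waves of lower frequencies can contribute the same exponential order.

Our starting point is Colin de Verdi\`ere's reading \cite{CdV} of the heat expansion as a semi-classical expansion with $t=\hbar^2$. In the synchronous gauge, the coefficients are universal polynomials in the Taylor coefficients of the fields, graded by the dilations. We let the dilation parameter $\hbar$ be {\it complex} and estimate the coefficients by Cauchy's formula. The constants depend on the centre of the dilations, and we use two choices:
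\begin{itemize}
\item the centre of the loops which contribute to the trace, which gives sharp upper bounds for $a_k$ and its variations;
\item a point of the geodesic joining two perturbations, which gives the positivity of the second variation, uniformly in $k$.
\end{itemize}
An iteration then produces analytic approximations of $g$ whose radii of analyticity stay bounded below.

Section 1 contains the statements and Section 2 the scaling. The two choices of centre are treated in Sections 3 and 4. Sections 5 to 7 complete the proof. A Gaussian estimate for complex coefficients is proved in the Appendix.

\section{Growth of the heat coefficients}

A smooth metric is called {\it analytic} if, at every point, its coefficients in normal coordinates are real analytic near the origin. Equivalently, it is analytic in some real analytic atlas compatible with the smooth structure.

\begin{theo}\label{main}
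For a smooth closed Riemannian manifold $(M,g)$, the following are equivalent:
\begin{enumerate}
\item $g$ is analytic;
\item there is $A$ such that $|a_k(g)|\le A^{k+1}k!$ for all $k$;
\item there is $A$ such that $(-1)^ka_k(g)\le A^{k+1}k!$ for all $k$.
\end{enumerate}
\end{theo}

\begin{coro}
A smooth closed Riemannian manifold isospectral to an analytic one is analytic.
\end{coro}

\begin{coro}\label{res}
Let $n\ge3$ be odd. Let $g$ be a smooth metric on $\R^n$ which is Euclidean outside a compact set and is not flat. Then $\Delta_g$ has infinitely many resonances.
\end{coro}

\begin{rem}
Deducing the existence of resonances from heat coefficients is a known method, see \cite{SBT,SZ}. The results known to us for general metrics use the sign of $a_2$, and so are limited to low dimensions.
\end{rem}

To prove Corollary \ref{res}, we use the Poisson formula \cite{Zw}: for $T\ne0$, the relative trace $w(T)$ of $\cos T\sqrt{-\Delta_g}$ equals $\frac12\sum e^{-i\lambda|T|}$, the sum being over the resonances. The relative heat trace is $(4\pi t)^{-1/2}\int e^{-T^2/4t}w(T)dT$. Suppose the sum is finite. Distributions supported at $T=0$ give only negative powers of $t$. Comparing the coefficients of $t^{j+1/2}$, $j\ge 0$, we get
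\[ a_{j+(n+1)/2}=\frac{(4\pi)^{n/2}4^jj!}{\sqrt\pi\,(2j+1)!}\sum(-i\lambda)^{2j+1}. \]
By locality, these are also the heat coefficients of the torus obtained by gluing the opposite faces of a large cube. By Theorem \ref{main}, this torus is analytic. It is flat on an open set, hence flat.

\section{The synchronous gauge and the scaling}

Until Section 6, the letters $C,c$ denote positive constants depending only on $n$. The constants $\eps_0$, and then $\eps\le\eps_0$, are chosen small in terms of $n$.

\subsection{Norms of Taylor series}

Write a Taylor series on $\R^n$ as $f=\sum f_m$, with $f_m$ homogeneous of degree $m$. Put
\[ \|f_m\|=\sup_{\omega\in S^{n-1}}|f_m(\omega)|,\qquad [f]_b=\sum_m e^{bm^{3/4}}\|f_m\| . \]
Let $\B\subset\C^n$ be the closed Lie ball, the convex hull of the vectors $e^{i\phi}\omega$. These vectors form its Shilov boundary \cite{Hua}, so $|f_m|\le\|f_m\|$ on $\B$. We also have Kellogg's inequality $\|\pa_if_m\|\le m\|f_m\|$ \cite{Kel}.

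An analytic metric $g$ is {\it $\eps$-admissible} if its expression $g_x$ in normal coordinates at $x$ satisfies $[g_x-{\rm Id}]_1\le\eps$ for every $x$. If $g$ is analytic, then $\rho^{-2}g$ is $\eps$-admissible for small $\rho$. Note that
\begin{equation}\label{scal} a_k(\rho^{-2}g)=\rho^{2k-n}a_k(g).\end{equation}
Tensors will be written in the synchronous frame, which is parallel along the rays from $x$. Already when $[g_x-{\rm Id}]_{1/2}\le\eps_0$, the metric, this frame and the connection are holomorphic in $\B$, with each derivative uniformly bounded. The curvature is $O(\eps_0)$ there.

Let $X$ be the covariant derivative along the geodesic flow, acting on tensor fields pulled back to the unit sphere bundle $SM$. It generates a unitary group in $L^2(SM)$. The Taylor component of degree $m$ of a tensor field $u$ at $x$ is $X^mu(x,\cdot)/m!$. We put
\[ |u|_\sigma(x)=\sum_m\frac{\sigma^m}{m!}\sup_{\omega}|X^mu(x,\omega)| . \]

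\subsection{Nearby metrics}

For a small section $h$ of $S^2TM$, define the metric $g_h$ near $g$ by
\begin{equation}\label{gh} (g_h^{-1}-g^{-1})\,\frac{d{\rm vol}_{g_h}}{d{\rm vol}_g}=h .\end{equation}
In an orthonormal frame, $g_h^{-1}={\rm Id}+h+O(h^2)$ is a universal holomorphic function of $h$. The volume factor will be useful in Section 6.

\begin{lemm}\label{stab}
Let $g$ be $\eps'$-admissible with $\eps'\le\eps_0$, and let $0<\eta\le1/10$. If $h$ is analytic and $\beta=\sup_M|h|_{1-2\eta}\le e^{-C\eta^{-3}}$, then $(1-4\eta)^{-2}g_h$ is $(\eps'+\beta e^{C\eta^{-3}})$-admissible.
\end{lemm}

\begin{demo}
In the normal coordinates of $g$, the difference $g_h-g$ is $O(\beta)$ on $(1-2\eta)\B$. By Cauchy's estimates and Gronwall's lemma, the exponential map of $g_h$ at the origin is holomorphic on $(1-3\eta)\B$, and $O(\beta\eta^{-C})$-close to the identity in $C^1$. So the normal forms of the two metrics differ by $O(\beta\eta^{-C})$ there. Their components of degree $m$ therefore differ by at most $C\beta\eta^{-C}(1-3\eta)^{-m}$. We conclude with $\sum e^{m^{3/4}}(1-\eta)^m\le e^{C\eta^{-3}}$.
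\end{demo}

\subsection{Complex values of $\hbar$}

Let $P=\pa_iG^{ij}\pa_j+b^i\pa_i+c$, where the $G^{ij}=G^{ji}$ are scalars and $b^i,c$ are matrices. Its dilate is
\[ P_\hbar=\pa_iG^{ij}(\hbar y)\pa_j+\hbar b^i(\hbar y)\pa_i+\hbar^2c(\hbar y)=\sum\hbar^mP_m .\]
Let $K(\hbar;t,y,y')=\sum\hbar^mK_m(t,y,y')$ be the formal kernel of $e^{tP_\hbar}$, given by Duhamel's iteration around $P_0$. If $P$ is the local expression of a Laplacian with heat kernel $e(t,\cdot,\cdot)$, the usual parametrix shows that this series is the asymptotic expansion of $\hbar^ne(\hbar^2t,\hbar y,\hbar y')$, multiplied by the volume density at $\hbar y'$.

Let $D_R$ be the distance of the round sphere of radius $10R$, read in normal coordinates. On the ball $|y|\le R$, every function $D_R(z,\cdot)$ is geodesically convex. Hence, for the midpoint $\bar y$ of $y$ and $y'$,
\begin{equation}\label{mid} 2D_R(z,\bar y)\le D_R(z,y)+D_R(z,y').\end{equation}

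\begin{lemm}\label{ker}
Let $[g_x-{\rm Id}]_{1/2}\le\eps_0$. Assume that the coefficients of $P$ are holomorphic in $\B$, with derivatives bounded by $C$ up to a sufficiently high fixed order, and that $|G-g_x^{-1}|\le\eta\le\eps_0$ on $\B$.

Then there are kernels $K^R(\hbar;t,y,y')$, $R=2,3,\dots$, holomorphic in $|\hbar|\le1/R$ and in the coefficients of $P$, with the following properties. Each property holds also for the derivatives in $(y,y')$ of order $\le8$.
\begin{enumerate}
\item As $R\to\infty$, the coefficient of $\hbar^m$ in $K^R$ tends to $K_m$.
\item For $R\ge3$, $|\hbar|\le1/R$, $0<t\le1$ and $|y|,|y'|\le R$,
\[ |K^R|+|K^{R-1}|\le\Big(\frac{CR}t\Big)^C\exp\Big(-\frac{D_R(y,y')^2}{4(1+2\eta)t}\Big).\]
\item If moreover $|y|,|y'|\le R-3$, then $|K^R-K^{R-1}|$ obeys the same bound with $D_R(y,y')$ replaced by $\min_{R-2\le|z|\le R}\,(D_R(y,z)+D_R(z,y'))$.
\end{enumerate}
\end{lemm}

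The proof is in the Appendix. We always use this lemma in the same way. Let $\Pi$ be a product of formal kernels or of their derivatives, and $\Pi^R$ the corresponding product of the $K^R$'s. By Cauchy's inequality, the coefficient of $\hbar^m$ in $\Pi$ is bounded by
\begin{equation}\label{cauchy}
R_0^m\sup_{|\hbar|=1/R_0}|\Pi^{R_0}|+\sum_{R>R_0}R^m\sup_{|\hbar|=1/R}|\Pi^R-\Pi^{R-1}| .
\end{equation}

\section{Dilations about the centre of a loop}

In Sections 3 to 5, $g$ is $\eps$-admissible, its injectivity radius is at least 1, and ${\cal V}=2+{\rm Vol}(M,g)$. We write $F(h)=a_k(g_h)$. The letter $E$ stands for any quantity of the form ${\cal V}^C\exp(Ck^{3/4})$.

\begin{prop}\label{upper}
There is $C_0$ such that, for $k\ge C_0$, $0<\sigma_1\le\sigma_2\le1$ and $\sup_M|h|_{\sigma_2}\le k^{-C_0}$,
\begin{align*}
|F(0)|&\le E\,k!\,4^{-k},\\
|F'(0)v_1|&\le E\,k!\,(1+\sigma_1)^{-2k}\int_M|v_1|_{\sigma_1},\\
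|F'''(h)(v_1,v_2,v_3)|&\le E\,k!\,(\sigma_1+\sigma_2)^{-2k}\int_M|v_1|_{\sigma_1}|v_2|_{\sigma_2}|v_3|_{\sigma_2}.
\end{align*}
\end{prop}

Together with (\ref{scal}), the first bound gives $1\Rightarrow2$ in Theorem \ref{main}.

We will write $F'(h)v=\int_Mf(x;h,v)dx$. The density $f$ will depend only on the $2k$-jets of $h$ and $v$ at $x$, holomorphically, and will satisfy
\begin{equation}\label{dens}
|f(x;h,v)|\le E\,k!\,(\sigma_1+\sigma_2)^{-2k}|v|_{\sigma_1}(x)
\end{equation}
for all complex jets with $|h|_{\sigma_2}(x)\le2k^{-C_0}$. This gives the second bound. The third follows by Cauchy's estimates at each $x$. The first follows from $F'(0)g^{-1}=(k-n/2)F(0)$.

\subsection{The density}

Put $s=\lceil\sqrt k\rceil$ and $\vartheta=\sigma_1/\sigma_2$. The variation of the heat trace of $g_h$ is $t\,{\rm Trace}(\dot\Delta e^{t\Delta})$. After an integration by parts, it is the integral over $z_0\in M$ of $t\,v(z_0)$ contracted with derivatives of order $\le2$ of $e(t,z_0,z_s)$, taken at $z_s=z_0$. We write
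\[ e(t,z_0,z_s)=\int\prod_{j=0}^{s-1}e(t/s,z_j,z_{j+1})\,dz_1\cdots dz_{s-1}.\]
Modulo $O(t^\infty)$, only configurations of small diameter contribute.

The {\it centre} of such a configuration is the minimum point of the convex function
\[ x\mapsto\frac1{2k}\sum_{j=0}^{s-1}p_j\,d_g(x,z_j)^{2k},\qquad p_0=\vartheta^{-2k},\quad p_1=\dots=p_{s-1}=1.\]
This is a variant of the centre of mass \cite{Kar}. With $z_j=\exp_xy_j$, the gradient is $-Y(y)$, where $Y(y)=\sum p_j|y_j|^{2k-2}y_j$. The Hessian is
\[ H_x(y)=\sum p_j\big((2k-2)|y_j|^{2k-4}y_j\otimes y_j+|y_j|^{2k-2}S_x(y_j)\big),\]
where $S_x(y)$ is the Hessian at $x$ of $\frac12d_g(\cdot,\exp_xy)^2$. By the Jacobi equation, $S_x$ is holomorphic and bounded on $\B$.

Let $H_0$ be the same expression with $S_x={\rm Id}$. Since $H_0\ge\sum p_j|y_j|^{2k-2}$, the ratio $\det H_x(\hbar y)/\det H_0(\hbar y)$ is holomorphic in $\hbar$ and bounded by $C$, for real $y\neq0$ and $\max|\hbar y_j|\le1$.

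Insert $1=\int_M\delta(Y)\det H_x\,dx$ in the integral over the $z_j$'s. The measure $d\mu=\delta(Y)\det H_0\,dy$ on the cone $Y=0$ is the Lebesgue measure in the differences $y_j-y_0$. On this cone, $0$ lies in the convex hull of the $y_j$'s, so the product of the heat kernels has Gaussian decay in $y$.

Now put $t=\hbar^2$, replace $y$ by $\hbar y$ and expand in $\hbar$. All powers of $\hbar$ in front cancel. We obtain $F'(h)v=\int f\,dx$, where $f$ is the coefficient of $\hbar^{2k}$ in
\[ \int\Pi(\hbar,y)\,d\mu(y),\qquad \Pi=Q\Big[\prod_{j=0}^{s-1}K(\hbar;1/s,y_j,y_{j+1})\Big]_{y_s=y_0}.\]
Here $K$ is the formal kernel of $\Delta_{g_h}$ in the normal coordinates of $g$ at $x$, and $Q$ is a differential operator of order 2 in $(y_0,y_s)$. The coefficients of $Q$ contain $v(\hbar y_0)$, the volume densities and the ratio of determinants.

We may replace $h$ by its Taylor polynomial of degree $2k$. If $C_0$ is large, Kellogg's inequality shows that Lemma \ref{ker} applies, with $\eta=1/k$, to the operator dilated by $\sigma_2$. This remains true for complex $h$. The coefficients of $Q$ are holomorphic and bounded by $C^s|v|_{\sigma_1}(x)$ when $|\hbar|\le\sigma_2/R$ and $R\ge\max(1,r)$, where
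\[ r=\max\big(|y_0|/\vartheta,|y_1|,\dots,|y_{s-1}|\big).\]

\subsection{The length of a centred polygon}

Let $Y(y)=0$ and $r\le R$. Let $L$ be the $D_R$-length of the closed geodesic polygon with vertices $y_j$. We claim that
\begin{equation}\label{poly} L\ge2(1+\vartheta)\,s^{-1/2k}\,r .\end{equation}

We begin with a classical argument. Take two points which cut the polygon into arcs of equal length. By (\ref{mid}), the polygon lies in the ball of radius $L/4$ about their midpoint.

Put $L'=L/(2(1+\vartheta))$. Move this midpoint towards $y_0$ by the distance $L'-L/4$, stopping at $y_0$ if it is reached. The new point $z$ satisfies $D_R(z,y_j)\le L'$ and $D_R(z,y_0)\le\vartheta L'$.

The convex function $\sum p_jD_R(\cdot,y_j)^{2k}$ is critical at $0$, because $Y(y)=0$. So it is minimal there. Comparing its values at $0$ and $z$ gives $r^{2k}\le sL'^{2k}$, which is (\ref{poly}).

\subsection{Proof of the bound (\ref{dens})}

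Let $R_0=\lceil r\rceil+3$ and $|\hbar|=\sigma_2/R$. We omit for the moment the prefactor $(CsR)^{Cs}|v|_{\sigma_1}(x)$. By part 2 of Lemma \ref{ker}, the inequality $s\sum D_R(y_j,y_{j+1})^2\ge L^2$ and (\ref{poly}), each term $\Pi^{R_0}$ or $\Pi^R-\Pi^{R-1}$ is bounded by
\[ \exp\big(-(1+\vartheta)^2r^2s^{-1/k}/(1+2/k)\big).\]
By part 3, the differences are also bounded by $\exp(-s(R-2-r)^2/2)$.

Let $e^{-T}$ be the better of the available bounds. Then $R-4\le\sqrt T\,(1+Cs^{-1/2})/(1+\vartheta)$. Moreover $\mu\{r\le R\}\le(CR)^{ns}$. So (\ref{cauchy}) gives
\[ |f|\le|v|_{\sigma_1}(x)\sum_{R\ge4}(R/\sigma_2)^{2k}(CsR)^{Cs}\exp\Big(-\frac{(1+\vartheta)^2(R-4)^2}{1+Cs^{-1/2}}\Big).\]
By Stirling's formula, the sum is at most
\[ k!\,(\sigma_1+\sigma_2)^{-2k}\exp\big(C(ks^{-1/2}+s\log k)\big).\]
This proves (\ref{dens}) and Proposition \ref{upper}.

\section{Dilations along a geodesic}

\subsection{Two amplitudes}

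We consider two formal kernels of the form
\begin{equation}\label{amp} (4\pi\tau t)^{-n/2}e^{-d(x,y)^2/4\tau t}A(x,y,t),\qquad A=\sum_{j\ge0}t^jA_j(x,y).\end{equation}
Each $A_j$ is a bilinear form on the fibres ${\cal E}_x\times{\cal E}_y$ of a tensor bundle, smooth near the diagonal.

{\it Type I.} Here $\tau=1$, ${\cal E}=S^2TM$, and (\ref{amp}) is the heat parametrix of the rough Laplacian. The form $A_0(x,x)$ is the scalar product.

{\it Type II.} Here $0<\alpha<1$, $\tau=\alpha(1-\alpha)$ and ${\cal E}=\R\oplus S^2TM$. To $(U,h)\in{\cal E}_x$ we attach the operator on pairs of functions
\begin{equation}\label{D}
(f_1,f_2)\mapsto Uf_1f_2+t\,h^{ab}\big(\alpha^2f_2\nabla^2_{ab}f_1-2\tau\nabla_af_1\nabla_bf_2+(1-\alpha)^2f_1\nabla^2_{ab}f_2\big).
\end{equation}
Take the pair of scalar heat parametrices at times $\alpha t$ and $(1-\alpha)t$. Apply one such operator in $x$ and one in $y$, and multiply by $(4\pi t)^{n/2}$.

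The result has the form (\ref{amp}). Indeed, the bracket in (\ref{D}) is the Hessian at $\xi=0$ of
\[ f_1(\exp_x\alpha\xi)\,f_2(\exp_x(\alpha-1)\xi).\]
Let $\xi'$ be the analogous variable at $y$. The total phase $d_1^2/4\alpha+d_2^2/4(1-\alpha)$ of the two parametrices is critical at $\xi=\xi'=0$, for all $x,y$. Hence $2i$ derivatives produce at worst $t^{-i}$.

This also shows that $A_j$ is a polynomial in $\alpha$ of degree $\le j+4$. For $x=y$, the quadratic part of the phase is $|\xi-\xi'|^2/4$. Therefore
\begin{equation}\label{A0}
A_0(x,x)\big((U,h),(U',h')\big)=(U-\tfrac12{\rm tr}\,h)(U'-\tfrac12{\rm tr}\,h')+\tfrac12\langle h,h'\rangle .
\end{equation}

\subsection{Their homogeneous components}

Let $J(x,y)$ be the Jacobian of $\exp_x$ at $\exp_x^{-1}y$. For $(x,\omega)\in SM$, trivialize ${\cal E}$ by parallel transport along the geodesic $\gamma(a)=\exp_xa\omega$, and expand
\[ (JA)(\gamma(a_1),\gamma(-a_2),t)\sim\sum_mW_m(a_1,a_2,t).\]
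The polynomial $W_m$ is homogeneous of degree $m$, with $t$ of weight 2. The form $W_0=A_0(x,x)$ is parallel, and
\begin{equation}\label{XW} XW_m=(\pa_{a_1}-\pa_{a_2})W_{m+1}.\end{equation}
For $m\ge1$ and $\ell\ge0$, put $L_*=\max(\ell,\sqrt{2m})$ and $G_m(\ell)=L_*^me^{(\ell^2-L_*^2)/4}$.

\begin{lemm}\label{W}
Let $\theta_1,\theta_2\ge0$ with $\theta_1+\theta_2=1$, and let $\theta=\max(\theta_1,\theta_2)$. For both types, for $m\ge1$ and $0\le j\le3$,
\[ |X^jW_m(\theta_1\ell,\theta_2\ell,1)|\le C\eps\,e^{-cm^{3/4}}\theta^mG_m(\ell).\]
\end{lemm}

\begin{demo}
Put $y=\theta_1\ell\omega$ and $y'=-\theta_2\ell\omega$. The distance between $\hbar y$ and $\hbar y'$ is exactly $\hbar\ell$. So $\sum\hbar^mW_m$ is obtained by dividing derivatives of one or two formal kernels at $(y,y')$ by the corresponding Euclidean Gaussians. The other factors are $J$, the frames, the densities and the connection. They are holomorphic and bounded for $|\hbar|\le1/R$, $R\ge\max(1,\theta\ell)$. By (\ref{XW}), the same description holds for $X^jW_m$, as a coefficient of order $m'=m+j$.

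We apply (\ref{cauchy}) with $\eta=0$ and $R_0=\lceil\theta\ell\rceil+3$. We have $D_R(y,y')=\ell$. By (\ref{mid}), the minimum in part 3 of Lemma \ref{ker} is at least $L_R=\ell+2(R-R_0)$. Since $R\le\theta(L_R+8)$, we obtain the bound
\[ C\tau^{-C}\theta^m\sum_{R\ge R_0}(L_R+8)^{m+C}e^{(\ell^2-L_R^2)/4}.\]
For $L\ge\ell$, the concavity of the logarithm gives
\[ (L+8)^me^{(\ell^2-L^2)/4}\le G_m(\ell)\,e^{6\sqrt m}e^{-(L-L_*)^2/4}.\]
So our bound is at most $C(L_*/\tau)^Ce^{6\sqrt m}\theta^mG_m(\ell)$.

Next we remove the factor $(L_*/\tau)^C$. By Chebyshev's inequality, a polynomial of degree $\le p$, bounded by 1 on an interval $I$, is bounded by $C$ within the distance $|I|/p^2$ from $I$. Applied in the variable $\alpha$, this replaces $\tau^{-C}$ by $Cm^C$. Furthermore, $\ell^{-m}X^jW_m(\theta_1\ell,\theta_2\ell,1)$ is a polynomial of degree $\le m$ in $1/\ell$. Hence its bound for $2m\le\ell\le2m(m^2+1)$ extends to all larger $\ell$. We have now proved
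\[ |X^jW_m|\le e^{C\sqrt m}\theta^mG_m(\ell),\]
using only that $[g_x-{\rm Id}]_{1/2}\le\eps_0$.

Finally, we use the homogeneity. The quantity estimated depends only on the Taylor polynomial of degree $m'$ of $g_x$. It is multiplied by $\lambda^{m'}$ when $g_x$ is replaced by $g_x(\lambda\,\cdot)$. Choose $\lambda$ with $\lambda^{m'}=(\eps_0/\eps)\exp(m'^{3/4}/2)$. Then $\lambda^i\le(\eps_0/\eps)\exp(i^{3/4}/2)$ for $i\le m'$. So the dilated polynomial, which is still in normal form, satisfies $[\,\cdot-{\rm Id}]_{1/2}\le\eps_0$. Applying the previous bound to it gains the factor $\lambda^{-m'}$.
\end{demo}

\subsection{The bilinear forms}

Let $u,v$ be smooth sections of ${\cal E}$. Evaluate (\ref{amp}) on $(u(x),v(y))$ and integrate near the diagonal. For type II, integrate also over $\alpha\in[0,1]$. Let $B_k(u,v)$ be the coefficient of $t^k$ in the expansion of the result. Put
\[ \kappa_k=\frac1{(2k)!}\int_0^\infty(4\pi)^{-n/2}e^{-\ell^2/4}\ell^{2k+n-1}d\ell,\qquad c_k=\kappa_k\int_0^1\tau^kd\alpha .\]
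Then $\kappa_k\asymp k^{(n-1)/2}/k!$ and $c_k\asymp4^{-k}k^{-1/2}\kappa_k$. Define
\[ w_k(\nu)=(k/e)^ke^\nu\quad(\nu\le k),\qquad w_k(\nu)=\nu^k\quad(\nu\ge k),\]
and let $M_k=\max(|X|,k)$. From now on, norms of tensor fields without index are $L^2$ norms.

\begin{prop}\label{bil}
For $k\ge1$ and $i\in\{-1,0,1\}$, we have, for types I and II respectively,
\begin{align*}
\big|B_k(u,v)-(-1)^k\kappa_k\langle X^ku,X^kv\rangle\big|&\le C\eps\,\kappa_k\|w_k(|X|)u\|\,\|w_k(|X|)v\|,\\
\Big|B_k(u,v)-(-1)^kc_k\int_{SM}W_0(X^ku,X^kv)\Big|&\le C\eps\,c_k\|M_k^{k-i}u\|\,\|M_k^{k+i}v\| .
\end{align*}
\end{prop}

\begin{demo}
Parametrize the pairs of points by $(\gamma(\theta_1\ell),\gamma(-\theta_2\ell))$. The product volume becomes $J\ell^{n-1}d\ell$ times the Liouville measure. With $q=2k-m$, Taylor's formula shows that $B_k(u,v)$ is the sum, over $0\le m\le2k$, of
\[ \int_0^\infty\frac{e^{-\ell^2/4\tau}\ell^{q+n-1}}{(4\pi\tau)^{n/2}\,q!}\int_{SM}W_m(\theta_1\ell,\theta_2\ell,1)\big[(\theta_1X\otimes1-\theta_2\,1\otimes X)^q\,u\otimes v\big]\,d\ell ,\]
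integrated over $\alpha$ for type II.

This formula makes sense for all sections over $SM$ in the domain of $X^{2k}$. By (\ref{XW}), the derivative of the total integrand with respect to $\theta_1=1-\theta_2$ is in the range of $X$. So the sum does not depend on $\theta_1$. For every $\theta_1$, the term $m=0$ is the announced main term.

Decompose $u=\sum_{\nu\ge1}u_\nu$ according to the spectral sets $\nu-1\le|X|<\nu$, and decompose $v$ in the same way. For a field $W$ of bilinear forms,
\[ \Big|\int_{SM}W(u_{\nu_1},v_{\nu_2})\Big|\le\frac{C\max_{j\le3}\|X^jW\|_\infty}{(1+|\nu_1-\nu_2|)^3}\,\|u_{\nu_1}\|\,\|v_{\nu_2}\| .\]
Indeed, between two spectral intervals of length 1, the commutator with $iX$ is the multiplication by the difference of their centres, plus an operator of norm $\le1$. If the intervals are far apart, we invert it three times.

For each pair $(\nu_1,\nu_2)$, we choose the centre as follows:
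\[ \sigma_i=\min(1,k/\nu_i),\qquad\theta_i=\frac{\sigma_i}{\sigma_1+\sigma_2},\qquad x_i=\sigma_i\nu_i\le k .\]
Then
\[ \theta^m(\theta_1\nu_1+\theta_2\nu_2)^q\le4^{-k}(\sigma_1\sigma_2)^{-k}(x_1+x_2)^q .\]
By Lemma \ref{W}, the term of index $m\ge1$ of this pair is at most
\begin{equation}\label{pair}
\frac{C\eps\,e^{-cm^{3/4}}\|u_{\nu_1}\|\,\|v_{\nu_2}\|}{(1+|\nu_1-\nu_2|)^3}\;T_m,\qquad T_m=\frac{(x_1+x_2)^q\,I_m}{4^k(\sigma_1\sigma_2)^k\,q!} .
\end{equation}
Here $I_m=\int(4\pi\tau)^{-n/2}e^{-\ell^2/4\tau}\ell^{q+n-1}G_m(\ell)d\ell$, integrated over $\alpha$ for type II.

Put $L=\sqrt{2m}$. Since $m(q+1)\ge2k$, Stirling's formula gives
\begin{equation}\label{stir} z^q/q!\le C(m/k)^{1/2}e^z\qquad(z\ge0).\end{equation}

{\it Type I.} The part $\ell\ge L$ of $I_m$ is at most $(2k)!\kappa_k$. The part $\ell\le L$ is at most
\[ L^{n+2k}e^{-L^2/4}\le L^n(4k/e)^k\le CL^n(2k)!\kappa_k .\]
With (\ref{stir}), we get $T_m\le Cm^C\kappa_kw_k(\nu_1)w_k(\nu_2)$.

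{\it Type II.} We use $x_1+x_2\le2k$, and we claim that
\begin{equation}\label{II} (2k)^qI_m/q!\le Cm^C(2k)^{2k}c_k .\end{equation}
For the part $\ell\ge L$, this follows from $(2k)^q/q!\le(2k)^{2k}/(2k)!$.

For $\ell=zL$ with $z\le1$, extract the factor $e^{-\ell^2}$ from $e^{-\ell^2/4\tau}$. Since $\tau\le1/4$, the remaining Gaussian has mass at most $CL^n$ on $\ell\le L$. By (\ref{stir}), this part of the left side of (\ref{II}) is at most
\[ \frac{Cm^C}{\sqrt k}\sup_{0\le z\le1}L^{2k}e^{2kz-L^2(1+3z^2)/4}\le\frac{Cm^C}{\sqrt k}\Big(\frac ke\Big)^k\sup_{0\le z\le1}\Big(\frac{4e^{2z}}{1+3z^2}\Big)^k .\]
The last function of $z$ is increasing, so this equals $Cm^Ck^{-1/2}(ek)^k$. As $(2k)^{2k}c_k\asymp k^{(n-3)/2}(ek)^k$ and $n\ge2$, the claim follows. Thus
\[ T_m\le Cm^Cc_k\max(\nu_1,k)^k\max(\nu_2,k)^k .\]

We now sum (\ref{pair}) over $m$, and then over $\nu_1,\nu_2$ by Schur's test. The weights vary by a bounded factor on each unit interval. For $i=\pm1$, we also use that the ratio of $\max(\nu_1,k)$ and $\max(\nu_2,k)$ is at most $1+|\nu_1-\nu_2|$.
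\end{demo}

\section{An a priori estimate}

\subsection{Eigensections}

Let $\Lambda=(\nabla^*\nabla)^{1/2}$, acting on sections of $S^2TM$. For type I, we have $B_k(u,u)=(-1)^k\|\Lambda^ku\|^2/k!$. So Proposition \ref{bil} gives
\begin{equation}\label{B2} \|\Lambda^ku\|^2\le Ck^n\big(\|X^ku\|^2+k^{2k}\|u\|^2\big).\end{equation}
It also gives a uniform version of Boutet de Monvel's estimate \cite{BdM} for the holomorphic extensions of eigenfunctions.

\begin{lemm}\label{eig}
Let $u$ belong to the spectral subspace $\Lambda\le\mu$. For $0<\sigma\le1$ and $0<\eta\le1/2$,
\[ \big\|\,|u|_{(1-\eta)\sigma}\big\|+\sigma^{n/2}\sup_M|u|_{(1-\eta)\sigma}\le e^{C/\eta}e^{\sigma\mu}\|u\| .\]
\end{lemm}

\begin{demo}
Put $U_k=\|X^ku\|^2/k!^2$. By Stirling's formula,
\[ w_k(\nu)^2\le C\nu^{2k}+Ck^{-1/2}k!^2\sum_{j\le k}\nu^{2j}/j!^2 .\]
For small $\eps$, Proposition \ref{bil} therefore gives
\[ U_k\le C\mu^{2k}\|u\|^2/k!^2+k^{-1/2}\sum_{j<k}U_j .\]
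By induction on the partial sums,
\[ U_k\le Ce^{C\sqrt k}\|u\|^2\sum_{j\le k}\mu^{2j}/j!^2\le Ce^{C\sqrt k}\sigma^{-2k}e^{2\sigma\mu}\|u\|^2 .\]
The function $X^ku(x,\cdot)$ is a polynomial of degree $k$ on the sphere. So its maximum is at most $C(1+k)^n$ times its $L^2$ norm. Summing over $k$ gives the $L^2$ bound.

Now let $d(x,x')\le c\eta\sigma$. By Gronwall's lemma, the geodesics issued from $x'$ extend to complex times of modulus $\le(1-3\eta/4)\sigma$. In the normal coordinates at $x$ they stay in $(1-\eta/2)\sigma\B$, and their parallel frames are bounded. Hence
\[ |u|_{(1-\eta)\sigma}(x')\le C\eta^{-1}|u|_{(1-\eta/2)\sigma}(x).\]
Averaging over $x$ gives the uniform bound.
\end{demo}

\subsection{The second variation}

\begin{prop}\label{pos}
If $k\ge C$ and ${\rm div}\,h=0$, then
\[ (-1)^kF''(0)(h,h)\ge c_k\big(C^{-1}\|X^kh\|^2-C{\cal V}k^{2k}\|h\|_{C^2}^2\big).\]
\end{prop}

\begin{demo}
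Conjugate $\Delta_{g_h}$ by the square root of $d{\rm vol}_{g_h}/d{\rm vol}_g$. It becomes $\Delta+Q_1+Q_2+O(h^3)$, with
\[ Q_1=\nabla_ah^{ab}\nabla_b+U,\qquad U=\tfrac14\Delta f,\qquad f={\rm tr}\,h .\]
The operator $Q_2$ has order 2, and its coefficients are $O(\|h\|^2_{C^2})$. The second variation of the heat trace is
\[ 2t\,{\rm Trace}(Q_2e^{t\Delta})+t^2\int_0^1{\rm Trace}\big(Q_1e^{\alpha t\Delta}Q_1e^{(1-\alpha)t\Delta}\big)d\alpha .\]
By (\ref{cauchy}) at $y=y'=0$, the first term contributes at most ${\cal V}e^{C\sqrt k}k!\,\|h\|^2_{C^2}$. This fits in the error term, because $c_kk^{2k}\ge k^{-C}(e^2/4)^kk!$.

In the second term, we may replace the heat kernels by parametrices, uniformly in $\alpha$. Indeed, all the derivatives can be put on the remainder, and the other kernel is bounded in $L^1$. Since ${\rm div}\,h=0$, the integral $t\int(Q_1f_1)f_2$ equals the integral of the expression (\ref{D}) attached to $(tU,h)$. Hence the second term contributes
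\[ B_{k-2}(U,U)+B_{k-1}(U,h)+B_{k-1}(h,U)+B_k(h,h),\]
with forms of type II. Put
\[ \xi_1^2=c_{k-2}\|X^{k-2}U\|^2,\qquad\xi_2^2=c_k\|X^kf\|^2,\qquad\xi_3^2=c_k\|X^kh\|^2 .\]
We have $c_{k-1}^2/(c_kc_{k-2})\to1$ and $\xi_2^2\le n\xi_3^2$. By (\ref{A0}) and one integration by parts, the sum of the main terms of Proposition \ref{bil}, multiplied by $(-1)^k$, is at least
\[ \xi_1^2-(1+o(1))\xi_1\xi_2+\tfrac14\xi_2^2+\tfrac12\xi_3^2\ge c\,(\xi_1^2+\xi_3^2).\]
Taking $i=\pm1$ in the mixed terms, the errors are at most
\[ C\eps\big(\xi_1^2+\xi_3^2+{\cal V}c_kk^{2k}\|h\|_{C^2}^2\big).\]
The result follows for small $\eps$. The constant $\eps$ is now fixed.
\end{demo}

\subsection{The nonlinear estimate}

Put $r_0=2n+4$. For a smooth $h$, define
\[ \beta=e^k\|(1+\Lambda)^{r_0}h\|,\qquad N=(e/k)^k\|\max(\Lambda,k)^kh\| .\]
Let $\nu_l=k(1+1/k)^l$. Let $h_0$ be the part of $h$ where $\Lambda\le k$. For $l\geq1$, let $h_l$ be the part where $\nu_{l-1}<\Lambda\le\nu_l$. Then
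\begin{equation}\label{Nl} N_l=e^k(\nu_l/k)^k\|h_l\|\quad\hbox{satisfies}\quad\sum N_l^2\le e^2N^2 .\end{equation}

\begin{prop}\label{apriori}
There is $E_1={\cal V}^C\exp(Ck^{3/4})$ with the following property. If $k\ge C$, ${\rm div}\,h=0$, $\beta\le1/E_1$ and $(-1)^ka_k(g_h)\le4^{-k}k!$, then $N\le E_1$.
\end{prop}

\begin{demo}
Put $\sigma_l=(1-k^{-1/4})k/\nu_l$. Lemma \ref{eig} gives
\[ \big\|\,|h_l|_{\sigma_l}\big\|\le E\sigma_l^kN_l,\qquad\sum_l\sup_M|h_l|_{\sigma_l}\le E\beta .\]
The numbers
\[ 4^k(\sigma_l\sigma_{l'})^k(\sigma_l+\sigma_{l'})^{-2k}=\cosh\big(\tfrac12(l-l')\log(1+1/k)\big)^{-2k}\]
have sum at most $Ck$ in each index. So Proposition \ref{upper} gives
\[ |F(0)|+|F'(0)h|\le E\,4^{-k}k!\,(1+N).\]

Let $h(z)$, $z\ge0$, be the path with $h(0)=0$ and $\dot h=h_l$ on $]l,l+1[$. It tends to $h$ in $C^\infty$. The remainder in Taylor's formula of order 2 for $F(h)$ is
\[ \iint_{0<z'<z}\big(F''(h(z'))-F''(0)\big)\big(\dot h(z),\dot h(z')\big)\,dz'dz .\]
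For $z'\le l'+1$ we have $\sup|h(z')|_{\sigma_{l'}}\le E\beta$, which is at most $k^{-C_0}$ if $E_1$ is large. The third bound of Proposition \ref{upper} and Schur's test show that the remainder is at most $E\,4^{-k}k!\,\beta N^2$.

Finally, Proposition \ref{pos}, (\ref{B2}) and Sobolev's inequality give
\[ (-1)^kF''(0)(h,h)\ge4^{-k}k!\,(k^{-C}N^2-E\beta^2).\]
Altogether, $N^2\le E(1+N+\beta N^2)$. Since $N$ is finite, the last term can be absorbed when $E_1$ is large enough.
\end{demo}

\section{Gauge invariance}

From now on, $g$ is a fixed smooth metric, and the constants may depend on it. The Sobolev norms $\|\cdot\|_{H^j}$ are those of $g$. We need a variant of Ebin's slice theorem \cite{Ebin}, with constants independent of the base metric.

\begin{lemm}\label{gauge}
Let $g'$ be smooth and close enough to $g$ in $H^{r_0}$. There is a smooth diffeomorphism $\psi$, close to the identity in $H^{r_0+1}$, such that
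\[ \psi^*g=(g')_h,\qquad{\rm div}_{g'}h=0,\qquad\|h\|_{H^{r_0}}\le C\|g-g'\|_{H^{r_0}} .\]
\end{lemm}

\begin{demo}
Take $\psi=\exp^gY$ and define $h$ by (\ref{gh}). The map $(Y,g')\mapsto Z={\rm div}_{g'}h$ is smooth from $H^{r_0+1}\times H^{r_0}$ to $H^{r_0-1}$. Its derivative in $Y$ at $(0,g)$ is $Y\mapsto{\rm div}\,{\cal L}_Yg^{-1}$. This operator is elliptic and self-adjoint, and its kernel is the space ${\cal K}$ of Killing fields of $g$.

The implicit function theorem gives $Y\perp{\cal K}$ such that $Z\in{\cal K}$, with the required estimate. By elliptic regularity, $Y$ is smooth.

The field $\tilde Z=\psi^*Z$ is a Killing field of $\tilde g=\psi^*g$. Hence
\begin{align*}
-2\int g'(Z,\tilde Z)\,d{\rm vol}_{g'}&=\int\langle\tilde g^{-1}-g'^{-1},{\cal L}_{\tilde Z}g'\rangle\,d{\rm vol}_{\tilde g}\\
&=\int\tilde Z\big({\rm tr}(\tilde g^{-1}g')-\log\det(\tilde g^{-1}g')\big)\,d{\rm vol}_{\tilde g}=0 .
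\end{align*}
As a quadratic form on the finite dimensional space ${\cal K}$, the first integral is close to $\|Z\|^2$. So $Z=0$.
\end{demo}

\section{Analyticity from the heat expansion}

It remains to prove $3\Rightarrow1$ in Theorem \ref{main}. We choose a large $B$, then a small $\rho_0$, and put
\[ k_0=\lceil B\log(1/\rho_0)\rceil,\qquad\delta=\delta(k)=\tfrac1{320}(k_0/k)^{1/10}\quad(k\ge k_0).\]
We call {\it negligible} a factor bounded by $\rho_0^{-C}\exp\big(C(k^{3/4}+\delta^{-6})\big)$, with $C$ independent of $B,\rho_0,k$. We have $\delta^2k=320^{-2}k_0^{1/5}k^{4/5}$. So we can arrange that the finitely many negligible factors met below are all at most $e^{\delta^2k/100}$, for every $k\ge k_0$.

Let ${\cal S}(k,\rho,\eps')$ be the following statement: there is a smooth metric $g'$ such that $\rho^{-2}g'$ is $\eps'$-admissible and
\[ \|g-g'\|_{H^{r_0}}\le e^{-k(1+\delta(k)^2)} .\]

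\subsection{The first approximation}

Realize $M$ as an analytic submanifold of a Euclidean space. Extend $g$ to a smooth tensor field with compact support, and cut off its Fourier transform at the frequency $\mu=\rho_0^{-1/2}$. The result is entire, and bounded with its derivatives on $|{\rm Im}\,z|\le1/\mu$, uniformly in $\mu$.

Its restriction $g'$ to $M$ satisfies $\|g-g'\|_{H^{r_0}}=O(\rho_0^\infty)$. Its normal forms are holomorphic and bounded on balls of radius $c/\mu$. Since $\mu\rho_0\to0$, the statement ${\cal S}(k_0,\rho_0,\eps/2)$ holds for small $\rho_0$.

\subsection{The induction}

Assume ${\cal S}(k,\rho,\eps')$, with $k\ge k_0$, $\rho_0/2\le\rho\le\rho_0$ and $\eps'\le\eps$. We will prove
\begin{equation}\label{step}
{\cal S}\big(k+\lfloor\delta k/2\rfloor,\ (1-4\delta^2)\rho,\ \eps'+e^{-\delta^2k/4}\big).
\end{equation}

Apply Lemma \ref{gauge}, and then multiply both metrics by $\rho^{-2}$. The base metric $\rho^{-2}g'$ is $\eps$-admissible. Its injectivity radius is at least 1, because $g'$ is $C^3$-close to $g$. The number $E_1$ is negligible, and so are the constants of equivalence between $\|(1+\Lambda)^{r_0}\cdot\|$ and $\|\cdot\|_{H^{r_0}}$. Hence $\beta\le1/E_1$. By (\ref{scal}) and assumption 3,
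\[ (-1)^ka_k(\rho^{-2}\psi^*g)\le\rho^{2k-n}A^{k+1}k!\le4^{-k}k!\,.\]
So Proposition \ref{apriori} shows that $N$ is negligible.

Let $h^\flat$ be the sum of the $h_l$'s with $\nu_l\le(1+\delta)k$. If $\nu_l=(1+z)k$ with $0\le z\le\delta$, then (\ref{Nl}) gives
\[ e^{(1-\delta^2)\nu_l}\|h_l\|\le eN\,e^{k(z-\log(1+z)-\delta^2)}\le eN\,e^{-\delta^2k/2}.\]
Use Lemma \ref{eig} with $\eta=\delta^2$ and $\sigma=1-\delta^2$. Up to a negligible factor, we get $\sup|h^\flat|_{1-2\delta^2}\le e^{-\delta^2k/2}$. By Lemma \ref{stab}, the metric $g''$ defined by $h^\flat$ has the admissibility required in (\ref{step}).

On the other hand, the definition of $N$ gives
\[ \|(1+\Lambda)^{r_0}(h-h^\flat)\|\le Ck^{r_0}N\,e^{-k}(1+\delta)^{-k}.\]
We return to the original scale and transport $g''$ by $\psi^{-1}$, which does not affect admissibility. We obtain
\[ \|g-(\psi^{-1})^*g''\|_{H^{r_0}}\le e^{-k(1+2\delta/3)} .\]
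Since $(1+\delta/2)(1+\delta^2)\le1+2\delta/3$, this proves (\ref{step}).

\subsection{End of the proof}

Each step gains $\delta$ in the exponent and loses only $\delta^2$ in the radius. Let $k_j$ be the successive indices and $\delta_j=\delta(k_j)$. From $k_{j+1}\ge(1+\delta_j/3)k_j$ we get $\delta_j-\delta_{j+1}\ge\delta_j^2/40$. Hence
\[ \sum\delta_j^2\le\tfrac18,\qquad\prod(1-4\delta_j^2)\ge\tfrac12 .\]
For large $k_0$, we also have $\sum e^{-\delta_j^2k_j/4}\le\eps/2$. So the induction never stops.

It produces analytic metrics converging to $g$ in $C^3$. At every point, their normal forms are holomorphic and uniformly bounded on $(\rho_0/2)\B$. These normal forms converge to that of $g$ on a real ball about the origin. By Montel's theorem, $g$ is analytic. \hfill$\square$

\section*{Appendix: Gaussian bounds for the dilated operators}

We prove Lemma \ref{ker} by Davies' method of exponential weights \cite{Dav}. The constant is sharp because, by the Gauss lemma, the radial part of the dilated metric remains real.

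Choose cut-off functions $0\le\chi_R\le1$ with uniformly bounded derivatives, equal to 1 for $|y|\le R-1$ and to 0 for $|y|\ge R-\frac12$. Let $K^R$ be the heat kernel on $\R^n$ of
\[ P^R=\pa_i\big(G^{ij}(0)+\chi_R(G^{ij}(\hbar y)-G^{ij}(0))\big)\pa_j+\chi_R\big(\hbar b^i(\hbar y)\pa_i+\hbar^2c(\hbar y)\big).\]
These operators are defined by a holomorphic family of sectorial forms.

{\it Part 2.} Let $|\hbar|\le1/R$. The principal matrix of $P^R$, or of $P^{R-1}$, has the form ${\rm Id}+T+T'$. Here $T$ is symmetric and supported in $|y|\le R$, and
\[ T(y)y=0,\qquad|T(y)|\le2\eps_0|y|^2/R^2,\qquad|T'|\le\eta .\]
Let $\phi=\min(D_R(y',\cdot),3R)$, extended by the constant $3R$ for $|y|\ge4R$. Denote by $\nabla_\perp$ the angular gradient. Since $(z/\sin z)^2\ge1+z^2/3$, we have for small $\eps_0$
\[ |\nabla\phi|^2+2|T|\,|\nabla_\perp\phi|^2\le1 .\]
For $\lambda\ge0$, the real part of
\[ ({\rm Id}+T+T')(\nabla w-\lambda w\nabla\phi)\cdot(\nabla\bar w+\lambda\bar w\nabla\phi)\]
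is therefore at least $\frac12|\nabla w|^2-(1+2\eta)\lambda^2|w|^2$. The first order coefficients are $O(1/R)$. Hence
\[ \|e^{\lambda\phi}e^{tP^R}e^{-\lambda\phi}\|_{L^2\to L^2}\le\exp\big(t((1+2\eta)\lambda^2+C\lambda/R+C)\big),\]
and the same holds for $P^{R-1}$.

Choose $\lambda=D_R(y,y')/(2(1+2\eta)t)\le R/t$ and $\varrho=t/(10R)$. Between the balls of radius $\varrho$ about $y'$ and $y$, and at all times $\le t$, the semigroup then has norm at most
\[ C\exp\big(-D_R(y,y')^2/4(1+2\eta)t\big).\]
Apply the interior parabolic estimates at the scale $\varrho$, first in $y$ and then, for the transposed equation, in $y'$. This gives part 2, for the derivatives up to order 10. It also shows that the kernels are holomorphic in the parameters.

{\it Part 3.} By Duhamel's formula,
\[ e^{tP^R}-e^{tP^{R-1}}=\int_{t_1+t_2=t}e^{t_1P^R}(P^R-P^{R-1})e^{t_2P^{R-1}}dt_1 .\]
The middle operator is supported in $R-2\le|z|\le R$. There, $D_1=D_R(y,z)$ and $D_2=D_R(z,y')$ lie in $[1,2R]$. We have
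\[ D_1^2/t_1+D_2^2/t_2\ge(D_1+D_2)^2/t .\]
If $t_i\le t/(32R^2)$, we may add $1/(2t_i)$ to the right side, which absorbs the factor $t_i^{-C}$. So part 3 follows from part 2.

{\it Part 1.} The Taylor coefficients of $e^{tP^R}$ at $\hbar=0$ are given by the same iterated Duhamel integrals as the $K_m$'s, with $\chi_R$ inserted in the coefficients of the $P_j$'s, $j\ge1$. On the Schwartz space, these truncated operators are equicontinuous and converge strongly to the $P_j$'s. So the kernels converge to $K_m$ as distributions. By part 3 and Cauchy's inequality, they converge locally uniformly in $(y,y')$, together with their derivatives. \hfill$\square$

\end{document}
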